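\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\dx}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\En}{\mathcal{E}}
\newcommand{\CD}{\mathsf{CD}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[A contraction theorem on the sphere]{A finite-dimensional Caffarelli
contraction theorem on the sphere and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

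\begin{abstract}
We prove a version of Caffarelli's contraction theorem on the round sphere,
with Lipschitz constant one. Let $N>n$ be real. Consider a probability density
on a convex subset of $\Sph^n$ whose $(N-n)$-th root extends to a concave
$1$-homogeneous function; for smooth densities this is the curvature-dimension
condition $\CD(N-1,N)$. We show that it is the image of the model density on
the hemisphere under a $1$-Lipschitz map. We deduce sharp lower bounds for all
eigenvalues and a sharp contraction theorem for concave weights on unbounded
convex subsets of $\R^n$.
\end{abstract}

\keywords{contraction theorem, curvature-dimension condition, convex rings,
$p$-capacitary potential, thin hypersurfaces, eigenvalue comparison}

\maketitle

\section{Introduction}

\subsection{Motivation and context}

In this paper we construct measure-preserving contractions between weighted
domains of the round sphere. By a contraction we mean a $1$-Lipschitz map. The
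model statement is Caffarelli's theorem \cite{Ca}: a probability measure on
$\R^n$ with a log-concave density relative to the standard Gaussian is the image
of the Gaussian under a contraction. Such a map transfers isoperimetric and
functional inequalities, and it compares all the eigenvalues of the two spaces
at once \cite{Mi}.

In the sense of curvature-dimension conditions, the Gaussian space has infinite
dimension. It has been asked in several forms whether Caffarelli's theorem has a
finite-dimensional version with the sphere as model space (see \cite{Mi},
\cite[Sec.~4]{BJ}, \cite{FFGZ} and \cite{GS}). The following is known:
\begin{enumerate}[-]
\item Milman's conjecture \cite{Mi}, which concerns metrics on $\Sph^n$ with
$\mathrm{Ric}\geq n-1$, is true for $n=2$ and false for $n\geq3$ (see
\cite{Ar,AHZ} and the references therein);
\item the question of Beck and Jerison \cite{BJ}, whether the uniform measure on
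a hemisphere can be contracted injectively onto every log-concave measure on a
convex subset, has a negative answer \cite{FFGZ};
\item the answer is positive when the target is the \emph{uniform} measure on a
convex subset, by a recent theorem of Aryan, Han and Zhu \cite{AHZ}.
\end{enumerate}
For non-uniform targets, \cite{AHZ} gives a sufficient condition in dimension
two, by an argument specific to that dimension.

We treat non-uniform targets in every dimension. As in Caffarelli's theorem, the
target is only required to satisfy a curvature-dimension condition, and the
source is the model measure for that condition (Theorem~\ref{th.main}). The
effective dimension is an arbitrary real number $N>n$. The existence statements
of \cite{AHZ} for convex subsets and of \cite{Ca} for the Gaussian are the two
limiting cases $N\to n$ and $N\to\infty$.

\subsection{Contractions on the sphere and spectral comparison}

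Throughout the paper we fix an integer $n\geq1$ and a real number $m>0$, and we
set $N=n+m$. Points of $\R^{n+1}$ are written $x=(x_0,\dots,x_n)$. The model is
the hemisphere $\Sph^n_+=\Sph^n\cap\{x_n\geq0\}$ with the probability measure
\[
\dx\sigma_m=c_{n,m}\,x_n^m\dx\mathrm{vol}\,.
\]
For maps between subsets of unit spheres, it is equivalent to be a contraction
for the geodesic or for the Euclidean distance.

\begin{theorem}\label{th.main}
Let $\Gamma\subset\R^{n+1}$ be a non-empty open convex cone, and let
$h:\Gamma\to(0,+\infty)$ be concave and homogeneous of degree one. Let $\mu$ be
the probability measure on $\Gamma\cap\Sph^n$ proportional to
$h^m\dx\mathrm{vol}$. Then there exists a contraction
$T:\Sph^n_+\to\overline\Gamma\cap\Sph^n$ such that
\[
T_\#\sigma_m=\mu\,.
\]
In particular, if $N$ is an integer, then $\mu$ is the image of the uniform
probability measure on $\Sph^N$ under a contraction.
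\end{theorem}

These are the weights of the isoperimetric inequality in cones of \cite{CRS}. If
$h$ is smooth, the $N$-dimensional Bakry--\'Emery tensor of $\mu$ is
$(n-1)g-m\nabla^2h/h$, where $g$ is the round metric. It is bounded below by
$(N-1)g$ if and only if $\nabla^2h+hg\leq0$, that is, if and only if the
homogeneous extension of $h$ is concave. Thus our assumption is the condition
$\CD(N-1,N)$. The Lipschitz constant cannot be lowered, as the case
$\mu=\sigma_m$ shows.

We denote by $0=\lambda_0(\mu)\leq\lambda_1(\mu)\leq\dots$ the Neumann
eigenvalues of the weighted Laplacian, defined as the min-max values of
$\int|\nabla f|^2\dx\mu/\int f^2\dx\mu$ over Lipschitz functions.

\begin{corollary}\label{cor.spectrum}
Under the assumptions of Theorem~\ref{th.main} we have
$\lambda_k(\mu)\geq\lambda_k(\sigma_m)$ for all $k$. Explicitly, for every
integer $\ell\geq1$,
\[
\lambda_k(\mu)\geq\ell(\ell+N-1)\qquad\text{whenever}\quad
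k\geq\binom{n+\ell-1}{n}\,.
\]
\end{corollary}

The case $\ell=1$ is the Lichnerowicz bound. The corollary uses the geometry of
the sphere in an essential way, since a Ricci bound alone does not imply a
comparison of the higher eigenvalues \cite{Ar}.

\begin{remark}
Letting $m\to0$ gives a contraction from the uniform hemisphere onto any convex
subset with its uniform measure. At the other end, let $U\geq0$ be convex on
$\R^n$ and take $h(1,\xi)=1-U(\sqrt m\,\xi)/m$, where this is positive. After a
dilation by $\sqrt m$, the source and the target converge as $m\to\infty$ to the
standard Gaussian $\gamma$ and to a multiple of $e^{-U}\gamma$. We do not claim
that $T$ is injective, or optimal for the quadratic cost. On the sphere the
optimal map need not be Lipschitz, even for uniform targets \cite{AHZ}.
\end{remark}

\subsection{The Euclidean counterpart}

Let $\mu_0$ be the measure $\xi_n^m\dx\xi$ on $\R^n_+=\{\xi_n\geq0\}$, and let
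$B_\varrho$ be the ball of radius $\varrho$ centered at the origin of $\R^n$.
The next result concerns the condition $\CD(0,N)$.

\begin{theorem}\label{th.flat}
Let $\Omega\subset\R^n$ be open and convex, let $g:\Omega\to(0,+\infty)$ be
concave, and let $\mu$ be the measure $g^m\dx\xi$ on $\Omega$. Assume that
\[
\theta=\lim_{\varrho\to\infty}\frac{\mu(B_\varrho)}{\mu_0(B_\varrho)}>0\,.
\]
Then there exists a contraction $T:\R^n_+\to\overline\Omega$ such that
$T_\#(\theta\mu_0)=\mu$.
\end{theorem}

The limit always exists and is finite. A comparison of large balls shows that
$\theta$ cannot be replaced by a larger constant. For integer $N$, the theorem
implies that $\mu$ is a contraction of a multiple of the Lebesgue measure of
$\R^N$ with the same asymptotic volume growth.

\begin{remark}\label{rem.flat}
Theorem~\ref{th.main} does not extend to measures satisfying $\CD(N-1,N)$ on a
\emph{flat} space of dimension $n\geq2$. Set $\kappa=\sqrt{(N-1)/m}$. The
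density $\cos^m(\kappa|\xi|)$ on the ball of radius $\pi/(2\kappa)$ satisfies
this condition. Its support contains a triangle of perimeter
$3\sqrt3\,\pi/(2\kappa)$, which exceeds $2\pi$ when $11N>27n-16$. Triangles in a
unit sphere have perimeter at most $2\pi$, so no contraction from a unit sphere
or hemisphere covers this support. For Lipschitz bounds between polynomial-type
densities when both live on $\R^n$, see \cite{AF} and the references therein.
\end{remark}

\subsection{Weighted convex hypersurfaces}\label{sec.intro-hyp}

Theorem~\ref{th.main} is obtained by flattening a hypersurface in one more
dimension. We write $z=(x,y)\in\R^{n+1}\times\R$ and $S=\Sph^{n+1}$, and we set
$M^+=M\cap\{y>0\}$ for any set $M$. A set is \emph{symmetric} if it is invariant
under $z\mapsto\bar z=(x,-y)$. On hypersurfaces of $S^+$ we use the weighted
area
\[
\dx A=y^m\dx\mathcal H^n\,.
\]

\begin{theorem}\label{th.hyp}
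Let $K\subset S$ be a symmetric convex body contained in an open hemisphere.
Assume that $\partial K$ is smooth with positive principal curvatures. Then the
normalized measure $A$ on $\partial K^+$ is the image of $\sigma_m$ under a
contraction.
\end{theorem}

\begin{remark}
The unweighted statement is proved in \cite{AHZ} by running the inverse mean
curvature flow backwards, in the spirit of Kim and Milman \cite{KM}. We borrow
two ideas from \cite{AHZ}: the normal motion of nested convex hypersurfaces
gives contractions, and a convex domain is a limit of thin symmetric
hypersurfaces. For integer $m$, one could reach Theorem~\ref{th.hyp} by applying
the same flow to a hypersurface of revolution in $\Sph^{N+1}$. For other values
of $m$ there is no such hypersurface.

Our proof uses no parabolic equation. We follow the gradient lines of a weighted
$p$-capacitary potential between $\partial K$ and an equator, and we let
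$p\to1$. The relation between this limit and the inverse mean curvature flow is
due to Moser \cite{Mo}. The two main points are the convexity of the level sets
in the presence of the weight (Proposition~\ref{prop.convex}) and the choice of
an equator on which the flux becomes uniform (Proposition~\ref{prop.choice}).
\end{remark}

\subsection{From approximate to exact transport}

The maps that we construct are defined on part of the hemisphere only, and they
transport the measures only approximately. The following lemma shows that this
is enough.

\begin{lemma}\label{lem.limit}
Let $F_j:X_j\to S$ be contractions defined on Borel sets $X_j\subset\Sph^n_+$,
and let $\tau_j$ be probability measures carried by $X_j$. Assume that
$\tau_j\to\sigma_m$ and $(F_j)_\#\tau_j\to\mu$ weakly. Then there exists a
contraction $T$ from $\Sph^n_+$ onto the support of $\mu$ such that
$T_\#\sigma_m=\mu$.
\end{lemma}

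\begin{proof}
By Kirszbraun's theorem, $F_j$ extends to a contraction $\Sph^n_+\to\R^{n+2}$
for the Euclidean distances. A subsequence converges uniformly to a contraction
$T$. For continuous $f$ we have
$\int f\circ F_j\dx\tau_j\to\int f\circ T\dx\sigma_m$, hence $T_\#\sigma_m=\mu$.
Since $T$ is continuous and $\sigma_m$ has full support in a compact space, the
image of $T$ is the support of $\mu$.
\end{proof}

\subsection{Organization of the paper}

In Section~\ref{sec.potential} we study the capacitary potential and its
gradient flow for fixed $p$. In Section~\ref{sec.limit} we choose the equator,
let $p\to1$ and prove Theorem~\ref{th.hyp}. Theorem~\ref{th.main},
Corollary~\ref{cor.spectrum} and Theorem~\ref{th.flat} are deduced in
Section~\ref{sec.appl}.

\section{Capacitary potentials in a spherical ring}\label{sec.potential}

Let $K$ be as in Theorem~\ref{th.hyp}. We call $\{y=0\}$ the \emph{mirror}, and
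we identify it with $\R^{n+1}$. In this section we fix $p\in(1,1+m)$ and a unit
vector $e$ in the mirror such that
\[
K\subset H=H_e=\{z\in S:\ e\cdot z>0\}\,.
\]
The open set $R=(H\setminus K)^+$ is connected. Functions on $S^+$ are extended
to $\R^{n+2}\cap\{y\neq0\}$ so as to be even in $y$ and homogeneous of degree
zero.

\subsection{Definition of the potential}

We consider the energy and the equation
\begin{equation}\label{eq.p}
\En(f)=\int_{S^+}|\nabla f|^p\,y^m\dx\mathrm{vol}\,,\qquad
\operatorname{div}\big(|y|^m|\nabla u|^{p-2}\nabla u\big)=0\,.
\end{equation}
By homogeneity, the equation has the same meaning on $S$ and in $\R^{n+2}$. At a
point where $u$ is smooth and $\nabla u$ is a non-zero multiple of a unit vector
$\nu$, it reads, with Euclidean derivatives,
\begin{equation}\label{eq.nondiv}
\mathcal Lu:=\tr(Q_\nu D^2u)+\frac my\,\partial_yu=0\,,\qquad
Q_\nu=\mathrm{Id}+(p-2)\,\nu\otimes\nu>0\,.
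\end{equation}

We only use regularity theory away from the mirror, where the weight is smooth
and positive. There the following facts are classical.
\begin{enumerate}[(a)]
\item Weak solutions satisfy the strong maximum and minimum principles, and the
comparison principle holds between continuous sub- and supersolutions. Constant
boundary values are attained continuously under an exterior cone condition
\cite[Chapters 3, 6 and 7]{HKM}.
\item Bounded solutions satisfy local $C^{1,\alpha}$ estimates, up to smooth
parts of the boundary on which they are constant \cite{To,Li}. By Schauder
theory they are smooth near any such interior or boundary point at which the
gradient does not vanish.
\item Hopf's lemma holds: if a solution in a ball is $C^1$ up to a boundary
point $a$ and is strictly smaller (or strictly larger) in the ball than at $a$,
then its normal derivative at $a$ is not zero. This follows from (a) and the
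usual exponential barrier.
\end{enumerate}

Let $v=v_e$ be the minimizer of $\En$ among the functions
$f\in W^{1,p}_{\mathrm{loc}}(S^+)$ with $0\leq f\leq1$ that equal $1$ on $K^+$
and $0$ outside $H$. It exists and is unique by the direct method and strict
convexity. It is continuous on $S^+$, it solves \eqref{eq.p} in $R$, and
$0<v<1$ in $R$.

To stay away from the mirror, we introduce for small $\eta>0$ two auxiliary
minimizers of $\En$, defined by the constraints
\begin{align*}
v_\eta^-&=1\ \text{ on }K\cap\{y\geq2\eta\}\,,&
v_\eta^-&=0\ \text{ outside }H\cap\{y>\eta\}\,,\\
v_\eta^+&=1\ \text{ on }K\cup\{y\leq\eta\}\,,&
v_\eta^+&=0\ \text{ on }\{y\geq2\eta\}\setminus H\,.
\end{align*}
They take values in $[0,1]$, extend continuously to $S$, and solve \eqref{eq.p}
wherever their values are not prescribed.

\begin{lemma}\label{lem.approx}
As $\eta\to0$ we have $v_\eta^\pm\to v$ pointwise in $S^+$. Moreover, let
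$U\subset R$ be open and let $b:U\to[0,1]$ be continuous.
\begin{enumerate}[\rm(i)]
\item If $b$ is a supersolution that tends to $1$ at every point of
$\partial U\cap H^+$, then $v\leq b$ in $U$.
\item If $b$ is a subsolution that tends to $0$ at every point of
$(\partial U\setminus K)^+$, then $v\geq b$ in $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi(y)$ be equal to $1$ for $y\leq\eta$, to $0$ for $y\geq2\eta$, and
affine in between. Then $\En(\chi)=\mathcal O(\eta^{m+1-p})\to0$. The functions
$\min(v,1-\chi)$ and $\max(v,\chi)$ are competitors for $v_\eta^-$ and
$v_\eta^+$, so
\[
\En(v_\eta^\pm)\leq\En(v)+\En(\chi)\,.
\]
Every weak limit of $v_\eta^\pm$ in $W^{1,p}_{\mathrm{loc}}(S^+)$ is therefore a
competitor for $v$ with energy at most $\En(v)$, and so it equals $v$. The
convergence is locally uniform in $R$ by (b). At any other point of $S^+$ we
have $v_\eta^\pm=v$ for small $\eta$.

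For (i), we compare $v_\eta^-$ and $b$ in $U\cap\{y>\eta\}$. At each boundary
point of this set, either $v_\eta^-$ vanishes or $b$ tends to $1$. Hence
$v_\eta^-\leq b$, and we let $\eta\to0$. For (ii) we use $v_\eta^+$ in the same
way.
\end{proof}

\subsection{Convexity of the level sets}

For the $p$-Laplacian in Euclidean convex rings, the next result goes back to
Gabriel \cite{Ga} and Lewis \cite{Le}. We use their method in the convex hull
form of \cite{CS}. The weight is handled by the symmetry and the Cauchy--Schwarz
inequality.

\begin{proposition}\label{prop.convex}
If $a_1,\dots,a_k\in\R^{n+2}$ and their sum lie off the mirror, then
\[
v(a_1+\dots+a_k)\geq\min_i v(a_i)\,.
\]
\end{proposition}

\begin{proof}
We fix $\eta$ and $q>1$, and we write $v^\pm=v^\pm_\eta$. For $t\in(0,1]$, let
$C_t$ be the set of finite non-empty sums of vectors $a\neq0$ with
$v^-(a)\geq t$. It is a symmetric convex cone contained in $\{e\cdot z>0\}$. We
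claim that
\[
M:=\sup\{t^q-v^+(c):\ t\in(0,1],\ c\in C_t\}\leq0\,.
\]
The proposition follows from the claim by letting $q\to1$ and then $\eta\to0$.

Assume that $M>0$. The set $S\cap\{v^-\geq M/2\}$ is a compact subset of $H$,
so Carath\'eodory's theorem shows that the supremum is attained at some pair
$(t,c)$ with $c\in S$. Since $v^+(c)<1$, we have $c\notin K$ and $|y(c)|>\eta$,
and $v^+$ solves \eqref{eq.p} near $c$. By symmetry we may assume $y(c)>0$. The
strong maximum principle gives $S\cap\{v^-=1\}\subset K$. As $K$ is convex, this
forces $t<1$.

The point $c$ is not interior to $C_t$. Otherwise $v^+$ would attain its minimum
over the connected open set $(\operatorname{int}C_t)^+$ at $c$. It solves
\eqref{eq.p} near every point of this set where it is smaller than $1$, so it
would be constant on this set. This is impossible, because the set meets $K$.

Hence there is a unit vector $\nu$ with $\nu\cdot c=0$ and $\nu\cdot z\leq0$ on
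$C_t$. We write $c=\sum a_i$ with $v^-(a_i)\geq t$. Then $\nu\cdot a_i=0$. Since
$v^-<t$ on $\{\nu\cdot z>0\}$, we have $v^-(a_i)=t\in(0,1)$, so that
$y(a_i)\neq0$ and $v^-$ solves \eqref{eq.p} near $a_i$. We set $u=(v^-)^q$. By
Hopf's lemma,
\[
\nabla u(a_i)=-\nu/\alpha_i\qquad\text{with }\alpha_i>0\,.
\]
Thus $u$ is smooth near $a_i$, and
\begin{equation}\label{eq.strict}
\mathcal Lu(a_i)=(p-1)\,q(q-1)\,t^{q-2}\,|\nabla v^-(a_i)|^2>0\,.
\end{equation}

For small $\zeta\in\R^{n+2}$, the implicit function theorem provides numbers
$\beta_i(\zeta)$ such that
\[
u\big(a_i+\alpha_i\zeta+\beta_i(\zeta)\nu\big)=t^q-\nu\cdot\zeta\,,\qquad
\beta_i(\zeta)=\tfrac12\alpha_i^3D^2u(a_i)[\zeta,\zeta]+o(|\zeta|^2)\,.
\]
We set $\alpha=\sum\alpha_i$ and $\beta=\sum\beta_i$. We add these points and
use the definition of $M$ to get
\[
v^+\big(c+\alpha\zeta+\beta(\zeta)\nu\big)\geq v^+(c)-\nu\cdot\zeta\,.
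\]
At first order this gives $\nabla v^+(c)=-\nu/\alpha$, so $v^+$ is smooth near
$c$. At second order it gives
\[
\alpha^3D^2v^+(c)\geq\sum_i\alpha_i^3D^2u(a_i)\,.
\]
We take the trace against $Q_\nu$. With \eqref{eq.nondiv} for $v^+$ and
\eqref{eq.strict}, we obtain
\begin{equation}\label{eq.contradiction}
m\,\nu_y\,\frac{\alpha^2}{y(c)}>m\,\nu_y\sum_i\frac{\alpha_i^2}{y(a_i)}\,,
\end{equation}
where $\nu_y$ is the last component of $\nu$. In particular $\nu_y\neq0$. If
$z\in C_t$ and $\nu\cdot z=0$, then $\nu\cdot\bar z\leq0$ reads
$\nu_y\,y(z)\geq0$. Taking $z=c$ and then $z=a_i$, we find $\nu_y>0$ and
$y(a_i)>0$. Since $y(c)=\sum y(a_i)$, inequality \eqref{eq.contradiction}
contradicts the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The gradient flow}

On the boundary of $R$, the gradient of $v$ is always taken from inside $R$.

\begin{lemma}\label{lem.gradient}
The function $v$ is smooth and has no critical point on $\overline R\cap S^+$.
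We have $|\nabla v|\geq1/\pi$ on $\partial K^+$. Moreover, for $a\in R$ and $a'$
off the mirror,
\begin{equation}\label{eq.support}
v(a')\geq v(a)\quad\Longrightarrow\quad\nabla v(a)\cdot a'\geq0\,.
\end{equation}
In particular $\partial_yv\leq0$ in $R$.
\end{lemma}

\begin{proof}
Let $a\in R$ and let $C$ be the convex cone generated by $\{v\geq v(a)\}$. By
Proposition~\ref{prop.convex} we have $v\geq v(a)$ on $C^+$. As in the previous
proof, the strong minimum principle shows that $a$ is not interior to $C$. If
$\nu$ is an outer normal to $C$ at $a$, then $v<v(a)$ on $\{\nu\cdot z>0\}$. By
Hopf's lemma $\nabla v(a)$ is a negative multiple of $\nu$, which proves
\eqref{eq.support}. Since $\nabla v(a)\cdot a=0$, the choice $a'=\bar a$ gives
$\partial_yv(a)\leq0$. On $\partial H^+$ the gradient does not vanish, again by
Hopf's lemma.

Now let $a\in\partial K^+$ and let $\nu$ be the outer unit normal to $K$ at $a$.
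By symmetry $\nu_y\geq0$. The wedge $\{e\cdot z>0,\ \nu\cdot z>0\}$ is disjoint
from $K$, and it is the product of $\R^n$ and a planar sector of angle
$\omega\in(0,\pi)$. Let $(\varrho,\vartheta)$ be polar coordinates in the
sector, with $\vartheta=0$ on the face $e\cdot z=0$, and let
$b=\vartheta/\omega$. Then $|\nabla b|=1/(\omega\varrho)$ and
$\operatorname{div}(|\nabla b|^{p-2}\nabla b)=0$. The vector $\nabla b$ is a
non-negative combination of $e$ and $-\nu$, so $\partial_yb\leq0$. Therefore $b$
is a supersolution of \eqref{eq.p} for $y>0$, and Lemma~\ref{lem.approx} gives
$v\leq b$ in the wedge. As $v(a)=b(a)=1$ and $\varrho\leq1$ on $S$, we get
$|\nabla v(a)|\geq1/\pi$. The smoothness of $v$ now follows from (b).
\end{proof}

We denote by $\mathsf f_K$ and $\mathsf f_H$ the \emph{flux measures}
$|\nabla v|^{p-1}\dx A$ on $\partial K^+$ and on $\partial H^+$, and by
$|\mathsf f_K|$ and $|\mathsf f_H|$ their total masses.

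\begin{proposition}\label{prop.flow}
There is a diffeomorphism $\Phi$ from $\partial K^+$ onto an open subset of
$\partial H^+$ such that $\Phi^{-1}$ is a contraction and $\Phi_\#\mathsf f_K$
is the restriction of $\mathsf f_H$ to this subset. Moreover,
\begin{equation}\label{eq.masses}
\pi^{1-p}A(\partial K^+)\leq|\mathsf f_K|\leq|\mathsf f_H|\leq\En(v)\,.
\end{equation}
\end{proposition}

\begin{proof}
The vector field $-\nabla v/|\nabla v|^2$ is smooth on $\overline R\cap S^+$ and
tangent to $S$. Along a trajectory starting from $\partial K^+$, we have $v=1-s$
at time $s$, and $y$ is non-decreasing. So the trajectory stays away from the
mirror and reaches $\partial H^+$ transversally at time $1$. This defines
$\Phi$. Two such trajectories $a(s)$ and $a'(s)$ are at the same level at each
time, so \eqref{eq.support} gives
\[
\frac{\mathrm d}{\mathrm ds}|a-a'|^2
=2\,\frac{\nabla v(a)\cdot a'}{|\nabla v(a)|^2}
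+2\,\frac{\nabla v(a')\cdot a}{|\nabla v(a')|^2}\geq0\,.
\]
Hence $\Phi^{-1}$ is a contraction. By \eqref{eq.p} and the divergence theorem
in tubes of trajectories, the flow preserves the measures $|\nabla v|^{p-1}\dx A$
on the level sets. This proves the assertion on $\Phi_\#\mathsf f_K$ and, with
Lemma~\ref{lem.gradient}, the first two inequalities in \eqref{eq.masses}.

For the last one, let $J(t)=\int_{\{v=t\}^+}|\nabla v|^{p-1}\dx A$. By the
coarea formula, $\En(v)=\int_0^1J$. If $\psi\in C_c^\infty(0,1)$, then
$v+\eps\psi(v)$ is a competitor for $v$ when $|\eps|$ is small, and therefore
$\int_0^1\psi'J=0$. Thus $J=\En(v)$ almost everywhere. The backward flow carries
any compact subset of $\partial H^+$ into $\{v=t\}^+$ for all small $t$, and it
preserves the flux. The flux of this subset is therefore at most $\En(v)$.
\end{proof}

\section{The limit \texorpdfstring{$p\to1$}{p to 1}}\label{sec.limit}

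From now on $p=1+\delta$ with $\delta>0$ small. Let $K^\delta$ be the closed
$\delta$-neighborhood of $K$ in $S$. Since $\partial K$ has positive curvatures,
$K^\delta$ is still a symmetric convex body in an open hemisphere. Let
$W\subset\R^{n+1}$ be the closed cone generated by $K^\delta\cap\{y=0\}$, and
let
\[
W^*=\{e\in\R^{n+1}:\ e\cdot x\geq0\ \text{ for all }x\in W\}\,,\qquad
E=W^*\cap\Sph^n\,.
\]
The convex cone $W$ has non-empty interior and contains no line. The same holds
for $W^*$, so $E$ is homeomorphic to a closed ball. By symmetry and convexity,
$(x,y)\in K^\delta$ implies $x\in W$. Thus, for $e\in E$,
\begin{equation}\label{eq.gap}
K\subset H_e\qquad\text{and}\qquad\dist(K,\partial H_e)\geq\delta\,.
\end{equation}
We also fix $r\in(0,\pi/4)$ such that every point of $\partial K$ lies on a
closed geodesic ball of radius $r$ contained in $K$, and we set
$\Lambda=\exp(N\cot r)$. This constant does not depend on $\delta$.

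\subsection{The gradient on the equator}

\begin{lemma}\label{lem.body}
Let $e\in E$. The function $\varphi=1/|\nabla v_e|$ on $e^\bot\cap\{y\neq0\}$ is
the restriction of the support function, still denoted by $\varphi$, of a
symmetric convex body $L_e\subset e^\bot$. Moreover,
\begin{enumerate}[\rm(i)]
\item $\varphi(z)\geq\delta$ for all $z\in\partial H_e$;
\item $\varphi(z)\leq\Lambda\delta$ if $z\in\partial H_e\cap K^\delta$ lies on
the mirror.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\varphi$ is positive and homogeneous of degree one. For
$z\in e^\bot$ off the mirror we have
\begin{equation}\label{eq.taylor}
v(z+te)=t/\varphi(z)+o(t)\,,\qquad t\to0^+\,.
\end{equation}
Let $z=\sum z_i$, where all these vectors lie in $e^\bot$ and off the mirror. We
apply Proposition~\ref{prop.convex} to the points $z_i+t\varphi(z_i)e$ and let
$t\to0$. This gives $\varphi(z)\leq\sum\varphi(z_i)$. For arbitrary
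$z\in e^\bot$, consider the infimum of $\sum\varphi(z_i)$ over all
decompositions of $z$ into vectors of $e^\bot$ off the mirror. It is a finite
sublinear function, even in $y$, which extends $\varphi$. So it is the support
function of a symmetric compact convex set $L_e$. By (i), proved below, $L_e$
contains a neighborhood of $0$ in $e^\bot$.

Let $o\in S$ be a point of the mirror and let $\varrho=\dist(o,\cdot)$. In polar
coordinates about $o$, the measure $y^m\dx\mathrm{vol}$ is the product of
$\sin^N\!\varrho\dx\varrho$ and an angular measure. Hence $G(\varrho)$ solves
\eqref{eq.p} whenever $G'$ is a constant multiple of $\sin^{-N/\delta}$.

For (i) we take $o=e$. Let $d=\dist(\cdot,\partial H_e)$ and
$F(d)=\int_0^d\cos^{-N/\delta}$. By \eqref{eq.gap} and Lemma~\ref{lem.approx},
we have $v\leq F(d)/F(\delta)$ in $H_e^+\cap\{d<\delta\}$. So
$|\nabla v|\leq1/F(\delta)\leq1/\delta$ on $\partial H_e^+$, and (i) follows by
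symmetry and continuity.

Let $z$ be as in (ii). By \eqref{eq.gap}, the point
$\cos\delta\,z+\sin\delta\,e$ belongs to $\partial K$, and the inner normal of
$K$ there points along the geodesic towards $e$. We take
$o=\cos(r+\delta)\,z+\sin(r+\delta)\,e$. This point lies on the mirror, and
\[
B(o,r)\subset K\,,\qquad B(o,r+\delta)\subset H_e\,.
\]
Let $G$ be the radial solution with $G(r)=1$ and $G(r+\delta)=0$. By
Lemma~\ref{lem.approx} we have $v\geq G(\varrho)$ in
$(B(o,r+\delta)\setminus K)^+$. Since $\log\sin$ is concave,
\[
|G'(r+\delta)|\geq\frac1\delta
\left(\frac{\sin r}{\sin(r+\delta)}\right)^{N/\delta}
\geq\frac1{\Lambda\delta}\,.
\]
Let $e_y$ be the unit vector of the $y$-axis. The point
$a_t=z+\Lambda\delta\,t\,e+t^2e_y$ is off the mirror and satisfies
$v(a_t)\geq t+o(t)$. Let $z'\in(e^\bot)^+$. We apply
Proposition~\ref{prop.convex} to $a_t$ and $z'+t\varphi(z')e$, and we use
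\eqref{eq.taylor} at $z+z'$, near which $v$ is Lipschitz. This gives
$\varphi(z+z')\leq\Lambda\delta+\varphi(z')$. It remains to let $z'\to0$.
\end{proof}

\begin{lemma}\label{lem.continuity}
For fixed $\delta$, the centroid $s(e)$ of $L_e$ depends continuously on
$e\in E$.
\end{lemma}

\begin{proof}
Let $e_j\to e$ in $E$. We choose rotations $O_j=\exp(Z_j)$ of $\R^{n+1}$, with
$Z_j$ antisymmetric, such that $O_je=e_j$ and $Z_j\to0$. They act trivially on
$y$. Then $v_j=v_{e_j}\circ O_j$ is the potential of $O_j^{-1}K$ in $H_e$. Let
$\chi\in C_c^\infty(H_e)$ be equal to $1$ near $K$, and let
$\Psi_j(z)=\exp(\chi(z)Z_j)z$. These maps preserve $y$ and tend to the identity
in $C^1$. For large $j$ the function $v_e\circ\Psi_j$ is a competitor for $v_j$,
so $\limsup\En(v_j)\leq\En(v_e)$.

As in Lemma~\ref{lem.approx}, it follows that $v_j\to v_e$. By (b), the
gradients converge at every point of $\partial H_e^+$. Thus the support
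functions of $O_j^{-1}L_{e_j}$ converge to that of $L_e$ on a dense subset of
$e^\bot$. Being convex, they converge locally uniformly. Since $L_e$ has
non-empty interior in $e^\bot$, the centroids converge.
\end{proof}

\subsection{Choice of the equator}

The density of $\mathsf f_H$ with respect to $A$ is $\varphi^{-\delta}$. It is
nearly constant unless the origin is extremely close to the boundary of $L_e$,
relative to the size of $L_e$. We exclude this by a fixed point argument.

\begin{proposition}\label{prop.choice}
There exist $e\in E$, a number $D>0$ and a unit vector $\zeta\in e^\bot$ such
that
\begin{equation}\label{eq.choice}
1\leq D\,|\nabla v_e(z)|\leq\frac{(n+2)(1+\Lambda)}{|\zeta\cdot z|}
\qquad\text{for all }z\in\partial H_e^+\,.
\end{equation}
\end{proposition}

\begin{proof}
By symmetry, $s(e)$ lies in the mirror. It is also orthogonal to $e$. Let $P$ be
the nearest point projection of $\R^{n+1}$ onto $W^*$. Since the dual cone of
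$W^*$ is $W$, we have
\begin{equation}\label{eq.proj}
Px-x\in W\qquad\text{and}\qquad(Px-x)\cdot Px=0\,.
\end{equation}
For $e\in E$ and $x=e-s(e)$, the first property gives
$Px\cdot e\geq x\cdot e=1$. So $e\mapsto Px/|Px|$ is a continuous map from $E$
to itself, and it has a fixed point by Brouwer's theorem. For this $e$ we have
$Px=\lambda e$ with $\lambda>0$. The second property in \eqref{eq.proj} gives
$\lambda=1$, and the first one then gives $s:=s(e)\in W$.

If $s\neq0$, the point $s/|s|$ belongs to $\partial H_e\cap K^\delta$ and to the
mirror. As $s\in L_e$, Lemma~\ref{lem.body} gives
$|s|\leq\varphi(s/|s|)\leq\Lambda\delta$. In all cases we therefore have
$|s|\leq\Lambda\varphi(z)$ for every $z\in\partial H_e$.

By a classical inequality of Minkowski and Radon, the distance from the centroid
of a convex body in dimension $n+1$ to a supporting hyperplane is at least
$1/(n+2)$ times the corresponding width. Let $D$ be the diameter of $L_e$, and
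let $\zeta$ be the direction of a segment of length $D$ in $L_e$. For
$z\in\partial H_e$ we get
\[
(1+\Lambda)\,\varphi(z)\geq\varphi(z)-s\cdot z
\geq\frac{\varphi(z)+\varphi(-z)}{n+2}\geq\frac{D\,|\zeta\cdot z|}{n+2}\,.
\]
Finally $\varphi(z)\leq D$, because $0\in L_e$.
\end{proof}

\subsection{Proof of Theorem \ref{th.hyp}}

For each small $\delta$ we choose $e$ as in Proposition~\ref{prop.choice}, and
we let $\delta\to0$. By \eqref{eq.gap}, the function
$(1-\dist(\cdot,K)/\delta)_+$ is a competitor for $v$. Since
$\delta^{-\delta}\to1$, we have
\[
\En(v)\leq\delta^{-1-\delta}\int_{(K^\delta\setminus K)^+}y^m\dx\mathrm{vol}
=A(\partial K^+)+o(1)\,.
\]
With \eqref{eq.masses}, this shows that $|\mathsf f_K|$ and $|\mathsf f_H|$ both
tend to $A(\partial K^+)$. Since $\mathsf f_K\geq\pi^{-\delta}A$, the measure
$\mathsf f_K$ converges in total variation to $A$ on $\partial K^+$. Since
$\Phi_\#\mathsf f_K\leq\mathsf f_H$, the difference
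$\mathsf f_H-\Phi_\#\mathsf f_K$ tends to $0$ in total variation.

Let $C=(n+2)(1+\Lambda)$. By \eqref{eq.choice} and $y\leq1$,
\[
\int_{\partial H_e^+}\big|D^\delta|\nabla v|^\delta-1\big|\dx A
\leq\int_{\Sph^n}\big(C^\delta|x_0|^{-\delta}-1\big)\dx\mathrm{vol}
\longrightarrow0\,.
\]
We identify the closure of $\partial H_e^+$ with $\Sph^n_+$ by an isometry under
which $y$ becomes $x_n$. The last estimate shows that
$\mathsf f_H/|\mathsf f_H|\to\sigma_m$. Hence the probability measures
$\Phi_\#\mathsf f_K/|\mathsf f_K|$ converge to $\sigma_m$. Their images under
the contractions $\Phi^{-1}$ converge to the normalized measure $A$ on
$\partial K^+$. We conclude with Lemma~\ref{lem.limit}.\qed

\section{Thin limit and applications}\label{sec.appl}

\subsection{Flattening hypersurfaces}

Here we prove Theorem~\ref{th.main}. By Lemma~\ref{lem.limit}, the set of
probability measures on $S$ that are images of $\sigma_m$ under a contraction is
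weakly closed. We use this first to simplify the data.

Since $h$ is positive and homogeneous, $0\notin\Gamma$. After a rotation we have
$\Gamma\subset\{x_0>0\}$. Intersecting $\Gamma$ with the cones $\{x_0>|x|/j\}$,
we may assume that the convex set $\Omega=\{\xi\in\R^n:(1,\xi)\in\Gamma\}$ is
bounded. The function $g(\xi)=h(1,\xi)$ is concave, positive and bounded on
$\Omega$. In the coordinates $\xi$, the measure $\mu$ is proportional to
\begin{equation}\label{eq.chart}
g(\xi)^m\,(1+|\xi|^2)^{-(N+1)/2}\dx\xi\,.
\end{equation}
The closure $B$ of $\{(\xi,\tau):\xi\in\Omega,\ |\tau|\leq g(\xi)\}$ is a convex
body, symmetric in $\tau$. It is a Hausdorff limit of bodies with the same
symmetry that are smooth and positively curved \cite[Sec.~3.4]{Sc}. These bodies
have the same form, with functions $g_j$ on sets $\Omega_j$, and
$g_j\mathbf 1_{\Omega_j}\to g\mathbf 1_\Omega$ boundedly almost everywhere. So
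we may assume that $B$ is smooth and positively curved.

For $\eps>0$, let $K_\eps$ be the radial projection on $S$ of
$\{(1,\xi,\eps\tau):(\xi,\tau)\in B\}$. Affine maps and radial projection
preserve the positivity of the second fundamental form, so
Theorem~\ref{th.hyp} applies to $K_\eps$. The hypersurface $\partial K_\eps^+$
is parametrized by
\[
\Omega\ni\xi\mapsto\frac{(1,\xi,\eps g(\xi))}{\sqrt{1+|\xi|^2+\eps^2g(\xi)^2}}\,,
\]
and in these coordinates
\[
\eps^{-m}\dx A=\frac{g^m\sqrt{1+\eps^2|\nabla g|^2+\eps^2(g-\xi\cdot\nabla g)^2}}
{(1+|\xi|^2+\eps^2g^2)^{(N+1)/2}}\dx\xi\,.
\]
We have $\nabla g\in L^1(\Omega)$, because $\partial B$ has finite area. As
$\eps\to0$, this density converges in $L^1(\Omega)$ to \eqref{eq.chart}, and the
parametrization converges uniformly. So the normalized measures $A$ on
$\partial K_\eps^+$ converge weakly to $\mu$, seen as a measure on the mirror.
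This proves the first assertion of the theorem.

If $m$ is an integer, the map $\R^n\times\R^{m+1}\ni(x',w)\mapsto(x',|w|)$ is a
contraction from $\Sph^N$ to $\Sph^n_+$, and it sends the uniform probability
measure to $\sigma_m$. The second assertion follows by composition.\qed

\subsection{Comparison of the eigenvalues}

We prove Corollary~\ref{cor.spectrum} by the contraction principle of \cite{Mi}.
The map $f\mapsto f\circ T$ is an isometry from $L^2(\mu)$ into $L^2(\sigma_m)$
that sends Lipschitz functions to Lipschitz functions. A Lipschitz function $f$
is differentiable $\mu$-almost everywhere, so
$|\nabla(f\circ T)|\leq|\nabla f|\circ T$ holds $\sigma_m$-almost everywhere.
The min-max formula gives $\lambda_k(\mu)\geq\lambda_k(\sigma_m)$.

On functions of $x'=(x_0,\dots,x_{n-1})$, the weighted Laplacian of $\sigma_m$
acts as
\[
\sum_{i,j<n}(\delta_{ij}-x_ix_j)\,\partial_i\partial_j-N\,x'\cdot\nabla\,.
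\]
It preserves the polynomials of degree at most $\ell$, and it multiplies their
terms of degree $\ell$ by $-\ell(\ell+N-1)$. There are no boundary terms in the
integration by parts, since the weight vanishes on the boundary. The orthogonal
polynomials in $x'$ therefore form a complete system of eigenfunctions. Exactly
$\binom{n+\ell-1}{n}$ of them have degree less than $\ell$, which gives the
stated bound.\qed

\subsection{Spheres of large radius}

Finally we prove Theorem~\ref{th.flat}. We may assume that $0\in\Omega$. We
extend $g$ to an upper semicontinuous concave function on $\R^n$, equal to
$-\infty$ outside $\overline\Omega$. It is the infimum of a sequence of affine
functions $a_i\cdot\xi+b_i$ with $b_i>0$, and $\mu=g_+^m\dx\xi$. We set
\[
g_j(\xi)=\min_{i\leq j}\,(a_i\cdot\xi+b_i)\,,\qquad
g_*(\xi)=\inf_i\,a_i\cdot\xi\,.
\]
As $\varrho\to\infty$, the function $g(\varrho\xi)/\varrho$ decreases to
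$g_*(\xi)$. Hence the limit $\theta$ exists, and
$\theta\mu_0(B_1)=\int_{B_1}(g_*)_+^m$. For $j_0$ large, the integral of
$(\min_{i\leq j_0}a_i\cdot\xi)_+^m$ over $B_1$ is less than
$\frac32\theta\mu_0(B_1)$. So there exists $\varrho_0$ such that
\begin{equation}\label{eq.growth}
\int_{B_\varrho}(g_j)_+^m\dx\xi\leq\tfrac32\,\theta\,\mu_0(B_\varrho)
\qquad\text{for }j\geq j_0\,,\ \varrho\geq\varrho_0\,.
\end{equation}

We choose $R_j\to\infty$ such that $\max_{i\leq j}b_i/R_j\to0$. For
$x=(x_0,\tilde x)\in\R\times\R^n$ we set
\[
h_j(x)=\min_{i\leq j}\,(a_i\cdot\tilde x+b_ix_0/R_j)\,.
\]
On the sphere $S_j=R_j\Sph^n$ we consider the measures
$\mu_j=(h_j)_+^m\dx\mathrm{vol}$ and $\mu_{0,j}=(x_n)_+^m\dx\mathrm{vol}$, and
the ratio $\theta_j=\mu_j(S_j)/\mu_{0,j}(S_j)$. On the unit sphere,
$(h_j)_+$ converges boundedly to $(g_*)_+(\tilde x)$. For functions of
$\tilde x$ that are homogeneous of degree $m$, the integral over $\Sph^n$ is a
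fixed multiple of the integral over $B_1$. Hence $\theta_j\to\theta$. By
Theorem~\ref{th.main}, applied to the cone $\{h_j>0\}$, there are contractions
\[
T_j:S_j\cap\{x_n\geq0\}\to S_j\,,\qquad(T_j)_\#(\theta_j\mu_{0,j})=\mu_j\,.
\]

We use normal coordinates $\xi$ at the point $o_j=(R_j,0)$. With $t=|\xi|/R_j$,
we have $\tilde x=\frac{\sin t}t\,\xi$ and $x_0/R_j=\cos t\leq\frac{\sin t}t$.
It follows that the density of $\mu_j$ in these coordinates is at most
$(g_j)_+^m$, and that it converges locally in $L^1$ to $g_+^m$. Likewise
$\mu_{0,j}$ converges locally to $\mu_0$.

It remains to check that no mass is lost at infinity. Consider balls of fixed
radius $\varrho$ in the source, whose centers are at distance $d_j$ from the
boundary of the hemisphere. If $d_j\to d\in[0,+\infty]$, their
$\mu_{0,j}$-measure tends to
\begin{equation}\label{eq.balls}
\int_{B_\varrho}(\xi_n+d)_+^m\dx\xi\geq\mu_0(B_\varrho)\,,
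\end{equation}
which is infinite if $d=+\infty$. Given $\varrho_1>0$, we fix
$\varrho\geq\varrho_0$ such that $\frac32(1+\varrho_1/\varrho)^N<2$. If two
points of $T_j^{-1}(B(o_j,\varrho_1))$ were more than $2\varrho$ apart, then
$T_j$ would send two disjoint balls of radius $\varrho$ into
$B(o_j,\varrho+\varrho_1)$. For large $j$, this contradicts \eqref{eq.growth}
and \eqref{eq.balls}. So these preimages have bounded diameter.

The point $o_j$ lies in the support of $\mu_j$, so $o_j=T_j(q_j)$ for some
$q_j$. The same estimates show that $q_j$ stays at bounded distance from the
boundary of the hemisphere. After composing $T_j$ with an isometry of the
hemisphere, we may assume that $q_j$ stays at bounded distance from $o_j$. In
the coordinates $\xi$, a subsequence of $(T_j)$ then converges locally uniformly
to a contraction $T:\R^n_+\to\R^n$. For $f\in C_c(\R^n)$ and large $j$, the
functions $f\circ T_j$ are supported in a fixed bounded set. We can thus pass to
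the limit in
\[
\theta_j\int f\circ T_j\dx\mu_{0,j}=\int f\dx\mu_j\,,
\]
and we obtain $T_\#(\theta\mu_0)=\mu$. Since $T$ is continuous, its image lies
in the support $\overline\Omega$ of $\mu$.\qed

\end{document}
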